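\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathbf B}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Energy identity for harmonic map flow in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $N$ be arbitrary closed Riemannian manifolds, with $\dim M=n\ge3$. The energy lost at a singular time of harmonic map flow from $M$ to $N$ is carried by an $(n-2)$-rectifiable set, and its density is almost everywhere the total energy of finitely many bubbling harmonic $2$-spheres. The same identity holds at every time for limits of smooth flows and of their Ginzburg--Landau approximations.
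\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Throughout, $(M,g)$ and $N$ are closed connected Riemannian manifolds, and $N$ is isometrically embedded in $\R^K$. The negative gradient flow of the energy
\[
E(u)=\frac12\int_M|du|^2\,dV
\]
on maps $M\to N$ is \emph{harmonic map flow},
\begin{equation}\label{hm}
\p_tu=\Delta_gu+A(u)(du,du),
\end{equation}
where $A$ is the second fundamental form of $N$. Eells and Sampson \cite{ES} showed in 1964 that solutions remain smooth if $N$ is nonpositively curved. For other targets a singularity can form at a finite time $T$ \cite{CG,CDY}, and the weak limit $u(T)$ can have less energy than the flow had just before.

On a surface, the missing energy has been understood since the 1990s. It concentrates at finitely many points \cite{Struwe85}, where harmonic maps $\phi_j:S^2\to N$ split off, and these satisfy the \emph{energy identity} \cite{Qing,DT,Wang}
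\begin{equation}\label{2did}
\lim_{t\nearrow T}E(u(t))=E(u(T))+\sum_jE(\phi_j).
\end{equation}
Later work in dimension two has turned to the continuity of $u(T)$; see Song and Waldron \cite{SW} and, more recently, \cite{HLS,RWW}.

In dimension $n\ge3$ the theory rests on Struwe's monotonicity formula \cite{Struwe88}. In 1989, Chen and Struwe \cite{CS} used it to construct global weak solutions of \eqref{hm} as limits of the \emph{Ginzburg--Landau flow}
\begin{equation}\label{gl}
\p_tu=\Delta_gu-\kappa^{-2}\nabla F(u)
\end{equation}
as $\kappa\searrow0$. Here $F:\R^K\to[0,\infty)$ is a fixed smooth function that equals $\dist(\cdot,N)^2$ near $N$, is positive off $N$, and is constant outside a compact set. Energy now concentrates in codimension two; for instance, a solution in three dimensions can bubble along a circle \cite{DDPW}. Lin \cite{Lin} proved that the defect measure of a sequence of stationary harmonic maps is $(n-2)$-rectifiable. Li and Tian \cite{LT} and Lin and Wang \cite{LW3} obtained the corresponding result for flows, at almost every time.

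The analogue of \eqref{2did} is the assertion that the density of the defect measure is a sum of energies of harmonic $2$-spheres. When $N$ is a round sphere, this was proved in 2002 by Lin and Rivi\`ere \cite{LR} for stationary maps and by Lin and Wang \cite{LW3} for flows, at almost every time. Both proofs use conservation laws that come from the symmetries of the sphere. For general targets, the time-independent case was settled in 2024 by Naber and Valtorta \cite{NV}, and X.~Li \cite{Li} extended their method to Ginzburg--Landau critical points. To the best of our knowledge, the problem has remained open for flows into general targets.

\subsection{Main results}

We prove the energy identity for flows in all dimensions $n\ge3$, with no assumption on $N$. The result includes the singular time itself.

We first say what is meant by a bubble. Let $u_k$ be a sequence of solutions, which may all be equal. Fix a point $(p,t_0)$ and normal coordinates $z=(x,y)\in\R^2\times\R^{n-2}$ centered at $p$. A \emph{blow-up sequence} at $(p,t_0)$ is a sequence
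\[
u_{k_j}(z_j+r_jz,\ t_j+r_j^2t),\qquad k_j\to\infty,\quad (z_j,t_j)\to(0,t_0),\quad r_j\to0,
\]
whose domains exhaust $\R^n\times\R$. A \emph{bubble} at $(p,t_0)$ is a nonconstant harmonic map $\phi:S^2=\R^2\cup\{\infty\}\to N$ such that some blow-up sequence converges to $\phi(x)$ in $L^2_\loc(\R^n\times\R)$. In the theorems below, the coordinates are chosen so that $\{x=0\}$ is the approximate tangent space of $\Sigma$ at $p$.

\begin{thm}\label{thm:main}
Let $u:M\times[0,T)\to N$ be a smooth solution of \eqref{hm}, with $n=\dim M\ge3$ and $T<\infty$. There is a closed, countably $(n-2)$-rectifiable set $\Sigma\subset M$ of finite $\HH^{n-2}$-measure, away from which $u(t)\to u(T)$ smoothly, such that
\begin{equation}\label{measureid}
\tfrac12|du(t)|^2\,dV\rightharpoonup\tfrac12|du(T)|^2\,dV+\theta\,\HH^{n-2}\res\Sigma\qquad(t\nearrow T).
\end{equation}
For $\HH^{n-2}$-almost every $p\in\Sigma$, there are finitely many bubbles $\phi_{p,j}$ at $(p,T)$ with
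\begin{equation}\label{densityid}
\theta(p)=\sum_jE(\phi_{p,j}).
\end{equation}
In particular,
\[
\lim_{t\nearrow T}E(u(t))=E(u(T))+\int_\Sigma\sum_jE(\phi_{p,j})\,d\HH^{n-2}(p).
\]
If instead $T=\infty$, then \eqref{measureid} and \eqref{densityid} hold along a subsequence of any sequence $t_k\to\infty$, with the weak limit of $u(t_k)$ in place of $u(T)$ and with bubbles of the translated flows $u(\cdot,t_k+\cdot)$.
\end{thm}

Theorem \ref{thm:main} is a special case of a statement about sequences. By a \emph{solution with parameter $\kappa$} we mean a smooth solution of \eqref{gl} if $\kappa>0$, and of \eqref{hm} if $\kappa=0$. Its energy density is
\[
e(u)=\tfrac12|du|^2+V(u),
\]
where $V(u)=\kappa^{-2}F(u)$ if $\kappa>0$ and $V(u)=0$ if $\kappa=0$.

\begin{thm}\label{thm:sequences}
Let $u_k$ be solutions on $M\times[0,T)$, with $n\ge3$ and $T<\infty$, whose parameters $\kappa_k\ge0$ tend to zero and whose initial energies are bounded. After passing to a subsequence, $u_k\rightharpoonup u$ in $H^1(M\times(0,T))$ and $e(u_k(t))\,dV\rightharpoonup\mu_t$ for each $t<T$.

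For every $t\in(0,T]$, the left limit $\mu_{t-}$ exists and has the form
\[
\mu_{t-}=\tfrac12|du(t)|^2\,dV+\theta\,\HH^{n-2}\res\Sigma,
\]
where $\Sigma=\Sigma_t$ is closed, countably $(n-2)$-rectifiable, and of finite $\HH^{n-2}$-measure. For $\HH^{n-2}$-almost every $p\in\Sigma$, the density $\theta(p)$ is the sum of the energies of finitely many bubbles at $(p,t)$. We have $\mu_{t-}=\mu_t$ for all but countably many $t$.
\end{thm}

This applies in particular to the Chen--Struwe solution with arbitrary smooth initial data. A harmonic map between $2$-spheres is holomorphic or antiholomorphic, whatever the metrics, so we obtain an integrality statement.

\begin{cor}
If $N$ is a $2$-sphere with any metric, then the density $\theta$ in Theorems \ref{thm:main} and \ref{thm:sequences} is almost everywhere an integer multiple of the area of $N$.
\end{cor}

Our argument does not rely on \cite{NV} or \cite{Li}. For time-independent solutions it gives a short new proof of the energy identity in the smooth case. The theorem of \cite{NV} also covers stationary maps with singularities, which are not considered here. Note also that we estimate the energy of the necks and make no claim about their length.

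\subsection{Outline of proof}

The plan is taken from Song and Waldron's work on surfaces \cite{SW}. They confine the energy to a thin region of spacetime described by an \emph{outer energy scale}. Outside this region they estimate the angular energy directly and recover the radial energy from the stress-energy tensor. We let the variable $y$, tangent to the concentration set, play the role that time has in \cite{SW}. The $L^q$ bound on the stress-energy tensor used there is not available to us, and is replaced by a sign. There are three steps.

First, we define an outer energy scale on each slice $\{y=y_0\}$ by a cone condition (Definition \ref{defn:scale}). This confines the concentrating energy to a thin tube around a graph $x=h(y)$ with small Lipschitz constant (Proposition \ref{prop:graph}).

Second, we show that the region outside the tube has small energy (Theorem \ref{thm:neck}). The angular part is handled by the test function of Sacks and Uhlenbeck \cite{SU}. For the radial part, we test the stress-energy tensor, at each location and scale, against the dilation field normal to an affine approximation of $h$. This is the vector field in Allard's tilt-excess inequality \cite{Allard72}, and Naber and Valtorta \cite{NV} likewise use stationarity to compare radial with angular energy. The trace of the tensor over the normal plane is nonnegative, so the large contribution from inside the tube can be discarded. The remaining errors have to be summed over an unbounded number of scales. One of them is made small by cutting off much more slowly in $y$ than in $x$. The other is small by Dorronsoro's inequality \cite{Dor}, since $h$ has small gradient. These two observations take the place of the approximating submanifolds of \cite{NV}.

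Third, we rescale at the outer energy scale of a well-chosen slice, selected by a maximal function argument as in \cite{Lin,LR}. Almost no energy is lost, and each remaining concentration point carries a definite amount less than before. An outside-in induction, as in \cite{Parker,SW}, finishes the proof. Thus only the outermost neck ever has to be estimated.

\section{Basic identities}

\subsection{Conventions}

Put $m=n-2$. We write $D_r(a)\subset\R^2$ for discs, $B_r(y)\subset\R^m$ for balls in the tangential variable, and $\BB_r(p)$ for $n$-dimensional balls; an omitted center is the origin. In coordinates, $\nabla u=(\nabla_xu,\nabla_yu)$ is the Euclidean gradient. Constants depend on $n$, $N$ and $F$ unless we say otherwise.

If $u$ is a solution with parameter $\kappa$, then $u(z_0+rz,t_0+r^2t)$ is a solution with parameter $\kappa/r$ for the metric $g_{ij}(z_0+rz)$. When we speak of a sequence of solutions \emph{on $\R^n\times\R$}, we mean that the domains exhaust $\R^n\times\R$ and that the metrics converge smoothly on compact sets to the Euclidean metric. Blow-up sequences are of this kind.

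\subsection{Stress-energy tensor and pointwise energy identity}

The stress-energy tensor of a solution is $S=du\otimes du-e(u)\,g$. For every $\kappa\ge0$, differentiation gives
\[
\dv S=\p_tu\cdot du,\qquad \p_te(u)+|\p_tu|^2=\dv\dv S.
\]
The second formula is the pointwise energy identity of \cite[\S2.2]{SW}. For a compactly supported vector field $X$ and function $\varphi$, we therefore have
\begin{align}
-\int\langle S,\nabla X\rangle\,dV&=\int\p_tu\cdot du(X)\,dV,\label{stress}\\
\frac d{dt}\int\varphi\,e(u)\,dV&=-\int\left(\varphi|\p_tu|^2+\p_tu\cdot du(\nabla\varphi)\right)dV.\label{energy}
\end{align}

\begin{lemma}\label{lemma:static}
Let $u_k$ be solutions on $\R^n\times\R$ with $\p_tu_k\to0$ in $L^2_\loc$, and suppose that $e(u_k(0))\,dz\rightharpoonup\bar\mu$ for a Radon measure $\bar\mu$. Then $e(u_k(t))\,dz\rightharpoonup\bar\mu$ for every $t$, and $e(u_k)\,dz\,dt\rightharpoonup\bar\mu\otimes dt$.
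\end{lemma}

\begin{proof}
Given $\varphi\in C_c^\infty(\R^n)$ and a bounded interval $I\ni0$, put $Y_k(t)=\int\varphi^2e(u_k(t))\,dV$ and $J_k=\int_I\int_{\supp\varphi}|\p_tu_k|^2$. By \eqref{energy},
\[
\sup_I|Y_k-Y_k(0)|\le C_{\varphi,I}\left(J_k+\big(J_k\sup\nolimits_IY_k\big)^{1/2}\right).
\]
Since $J_k\to0$, the $Y_k$ are uniformly bounded on $I$, and then $Y_k-Y_k(0)\to0$ uniformly.
\end{proof}

\subsection{Dilation normal to a plane}\label{ss:dilation}

Fix a smooth nonincreasing function $\chi$ on $[0,\infty)$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, and $\chi'<0$ on $[\frac54,\frac74]$.

Suppose for the moment that $g$ is a constant metric on $\R^n$. Let $\Pi$ be an affine plane of codimension two through $z_0$, and write $z-z_0=z^\top+w$, with $z^\top$ tangent and $w$ normal to $\Pi$. Given $0<r\le R$, define
\begin{equation}\label{Xdef}
\varphi=\chi\Big(\frac{|z^\top|}R\Big),\qquad X=\varphi^2\chi\Big(\frac{|w|}r\Big)w,\qquad W=\varphi^2\,\frac{|w|}r\,\Big|\chi'\Big(\frac{|w|}r\Big)\Big|.
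\end{equation}

\begin{lemma}\label{lemma:dilation}
With $\hat w=w/|w|$, we have the pointwise inequality
\[
-\langle S,\nabla X\rangle\ge W\left(|du(\hat w)|^2-e(u)\right)-CR^{-2}|w|^2e(u).
\]
\end{lemma}

\begin{proof}
Let $d^\top u$ and $d^\perp u$ be the tangential and normal parts of $du$, and abbreviate $\chi=\chi(|w|/r)$. The derivative of $w$ is the projection onto the two-dimensional normal space, and $\nabla\varphi$ is tangential. Since $2e(u)-|d^\perp u|^2=|d^\top u|^2+2V$, we find
\[
-\langle S,\nabla X\rangle=\varphi^2\chi\left(|d^\top u|^2+2V\right)+W\left(|du(\hat w)|^2-e(u)\right)-2\varphi\chi\,du(\nabla\varphi)\cdot du(w).
\]
The last term is at most $\varphi^2\chi|d^\top u|^2+|\nabla\varphi|^2|w|^2|du|^2$ in absolute value.
\end{proof}

\subsection{Monotonicity formula}

We recall the following from \cite{Struwe88,CS}. There are constants $\rho_0,C>0$ depending on $(M,g)$ such that, for a solution $u$ on $M$ with energy at most $\Lambda$, the quantity
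\[
\Phi(\rho)=\rho^{-m}\int_M\zeta^2\exp\Big(-\frac{\dist(p,\cdot)^2}{4\rho^2}\Big)\,e\big(u(t_0-\rho^2)\big)\,dV
\]
satisfies
\begin{equation}\label{monotonicity}
\Phi(\rho_1)\le\exp\big(C(\rho_2-\rho_1)\big)\,\Phi(\rho_2)+C\Lambda(\rho_2-\rho_1)\qquad(0<\rho_1\le\rho_2\le\rho_0).
\end{equation}
Here $\zeta$ is a fixed cutoff function of $\dist(p,\cdot)$, equal to one near $p$. The solution need only be defined for $t_0-\rho_2^2\le t\le t_0-\rho_1^2$.

\section{Epsilon-regularity}

\subsection{Standard estimates}

The next theorem is due to Struwe \cite{Struwe88} and Chen--Struwe \cite{CS}; see also \cite{LWbook}. It follows from the localized monotonicity formula and the Bochner inequality $(\p_t-\Delta_g)e\le Ce(1+e)$, both of which hold uniformly in $\kappa$.

\begin{thm}\label{thm:epsreg}
(a) There exists $\eps_0>0$ as follows. Let $u$ be a solution on $\BB_1\times[-1,0]$, with any parameter, for a metric that is $\eps_0$-close to the Euclidean metric in $C^4$. If $\int_{-1}^0\int_{\BB_1}e(u)\le\eps_0$, then
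\[
\sup_{\BB_{1/2}\times[-1/4,0]}e(u)\le C\int_{-1}^0\int_{\BB_1}e(u).
\]

(b) Let $u_k$ be solutions on an open subset of spacetime, with $\kappa_k\to0$ and smoothly convergent metrics. If $e(u_k)$ is locally uniformly bounded, then a subsequence converges locally uniformly to a smooth solution $u$ of \eqref{hm}, and $e(u_k)\to e(u)$ in $L^1_\loc$.
\end{thm}

\subsection{Cylindrical sequences}

Write
\[
\gamma(u)=|\nabla_yu|^2+|\p_tu|^2+V(u).
\]

\begin{defn}
A sequence of solutions $u_k$ on $\R^n\times\R$ is \emph{cylindrical}, with \emph{limit measure} $\mu$, if $\gamma(u_k)\to0$ in $L^1_\loc(\R^n\times\R)$ and $e(u_k(0))\,dz\rightharpoonup\mu\otimes dy$, where $\mu$ is a finite measure on $\R^2$.
\end{defn}

By Lemma \ref{lemma:static}, the time $0$ can be replaced by any other time.

\begin{lemma}\label{lemma:cylindrical}
There exists $\eps_1>0$ such that the following hold for solutions $u_k$ on $\R^n\times\R$.

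(a) Suppose that $\gamma(u_k)\to0$ in $L^1_\loc$ and $\limsup_k\int_{D_R\times B_R}e(u_k(0))\le\Theta|B_R|$ for every $R$. Then a subsequence is cylindrical, with $\mu(\R^2)\le\Theta$.

(b) If $u_k$ is cylindrical and $\mu\ne0$, then $\kappa_k\to0$. A subsequence converges in $L^2_\loc$ to $\phi(x)$, where $\phi:S^2\to N$ is harmonic, and
\[
\mu=\tfrac12|\nabla\phi|^2\,dx+\sum_{i=1}^I\theta_i\delta_{x_i},\qquad\theta_i\ge\eps_1.
\]
Either $\phi$ is constant or $E(\phi)\ge\eps_1$.

(c) If $u_k$ is cylindrical, then $e(u_k)\to0$ locally uniformly on $\{x\notin\supp\mu\}$.
\end{lemma}

\begin{proof}
(a) Pass to a subsequence with $e(u_k(0))\,dz\rightharpoonup\bar\mu$. Insert $X=\varphi(z)\,\p/\p y^i$ in \eqref{stress} and integrate over $0\le t\le1$. Apart from $\int\!\!\int e(u_k)\,\p_{y^i}\varphi$, each term either contains a factor $\nabla_yu_k$ or comes from the deviation of the metric, and so tends to zero. By Lemma \ref{lemma:static}, $\p_{y^i}\bar\mu=0$. Hence $\bar\mu=\mu\otimes dy$, and the bound on $\mu(\R^2)$ follows.

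(b) Suppose that $\kappa_k\ge c>0$ along a subsequence. Since $|\nabla F|^2\le CF$, we have
\[
|(\p_t-\Delta_{g_k})u_k|^2\le C\kappa_k^{-2}V(u_k)\to0\quad\text{in }L^1_\loc.
\]
By interior estimates for the heat equation, $\nabla u_k$ subconverges strongly in $L^2_\loc$ to the gradient of a harmonic function of $x$. This function has finite energy on $\R^2$, so it is constant and $\mu=0$. Therefore $\kappa_k\to0$.

Let $x_1,\dots,x_I$ be the atoms of $\mu$ of mass at least $\eps_1$. If $\eps_1$ is small, Theorem \ref{thm:epsreg}(a) bounds $e(u_k)$ locally away from the sets $\{x=x_i\}$. There, Theorem \ref{thm:epsreg}(b) gives a limit $\phi$ that is independent of $y$ and $t$, hence harmonic, with $\mu=\frac12|\nabla\phi|^2dx$. By \cite{SU}, $\phi$ extends smoothly to $S^2$, and the energy of a nonconstant harmonic sphere has a positive lower bound, which we may take to be $\eps_1$. Convergence in $L^2_\loc$ follows from the local $H^1$ bounds.

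Part (c) follows from Lemma \ref{lemma:static} and Theorem \ref{thm:epsreg}(a).
\end{proof}

\subsection{Good slices}

For a solution $u$, we denote the energy of the slice over $y$ at time zero by
\[
f(y)=\int_{D_2}e(u)(x,y,0)\,dx.
\]

\begin{lemma}\label{lemma:slices}
Let $u_k$ be cylindrical with limit measure $\theta\delta_0$. After passing to a subsequence and translating time by a fixed amount, we have
\begin{equation}\label{goodtime}
\int_{D_2\times B_4}\gamma(u_k)\big|_{t=0}\,dz\to0,
\end{equation}
and there is a set $G\subset B_{1/2}$ with $|G|\ge\frac12|B_{1/2}|$ such that
\begin{align}
\sup_{y_0\in G}\ \sup_{0<R\le3}\ R^{-m}\int_{B_R(y_0)}|f_k-\theta|\,dy&\to0,\label{goodf}\\
\sup_{y_0\in G}\ \sup_{0<R\le1/2}\ R^{-n}\int_{-R^2}^{R^2}\int_{D_2\times B_R(y_0)}\gamma(u_k)\,dz\,dt&\to0.\label{goodgamma}
\end{align}
\end{lemma}

\begin{proof}
The functions $\Gamma_k(y,t)=\int_{D_2}\gamma(u_k)\,dx$ tend to zero in $L^1(B_6\times(-1,1))$. Extend them by zero. By the weak-type inequality, their maximal functions over parabolic cylinders tend to zero in measure, and hence almost everywhere along a subsequence. After taking a further subsequence, we can choose a time in $(-\frac12,\frac12)$ at which $\Gamma_k\to0$ in $L^1(B_6)$ and the maximal functions tend to zero for almost every $y$. Translate this time to $0$. This gives \eqref{goodtime}.

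We claim that $f_k\to\theta$ in $L^1(B_4)$. This is Allard's strong constancy lemma \cite{Allard86}, whose proof we recall. By Lemma \ref{lemma:cylindrical}(c), we may replace $f_k$ by $\tilde f_k=\int\zeta(x)e(u_k)\,dx$, where $\zeta$ is a cutoff for $D_1\subset D_2$. Taking $X=\zeta(x)\varphi(y)\,\p/\p y^i$ in \eqref{stress}, with $\varphi$ arbitrary, shows that
\[
\nabla\tilde f_k=\dv P_k+Q_k,\qquad P_k,Q_k\to0\text{ in }L^1(B_6).
\]
Now let $\varphi$ be a cutoff for $B_4\subset B_5$, and put $H_k=\varphi(\tilde f_k-\theta)$. Then $H_k\rightharpoonup0$ as measures, and $\nabla H_k=\dv(\varphi P_k)+Z_k$, where $Z_k$ is supported in $B_5$, is bounded in $L^1$, and tends weakly to zero. Thus
\[
H_k=\Delta^{-1}\dv\dv(\varphi P_k)+\Delta^{-1}\dv Z_k.
\]
The first term tends to zero in measure by the Calder\'on--Zygmund weak-type inequality. The second tends to zero in $L^1_\loc$, because the kernel of $\Delta^{-1}\dv$ is locally integrable. Since $H_k\ge-\theta$, the negative part of $H_k$ tends to zero in $L^1$. As $\int H_k\to0$, the claim follows.

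Along a further subsequence, the maximal function of $|f_k-\theta|\mathbf 1_{B_4}$ tends to zero almost everywhere. Egorov's theorem now provides $G$.
\end{proof}

\section{Estimate on the energy scale}\label{sec:scale}

In this section $u$ is a solution with parameter $\kappa$, and $e=e(u)$ is evaluated at time zero on $\bar D_2\times\bar B_4$. Fix $0<\alpha\le\frac1{20}$. The following definition is modeled on \cite[Definition 4.2]{SW}.

\begin{defn}\label{defn:scale}
Let $y_0\in B_{1/2}$ satisfy $f(y_0)>0$. Choose a point $a=a(y_0)\in\bar D_2$ at which $e(\cdot,y_0)$ is maximal, and put
\[
\lambda^\flat(y_0)=\max\left\{\kappa,\ \alpha\,e(a,y_0)^{-1/2}\right\}.
\]
The \emph{outer energy scale} $\lambda(y_0)$ is the least $\lambda\ge\lambda^\flat(y_0)$ such that, on $\bar D_2\times\bar B_4$,
\begin{equation}\label{cone}
|x-a|^2e(x,y)\le\alpha^2\quad\text{whenever}\quad|x-a|>\max\{\lambda,\ \alpha|y-y_0|\}.
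\end{equation}
\end{defn}

\begin{lemma}\label{lemma:scale}
Write $a=a(y_0)$ and $\lambda=\lambda(y_0)$.

(a) We have $e(a,y_0)\ge\alpha^2/\lambda^2$. If equality holds, then
\[
\int_{D_2\cap D_{3\lambda/\alpha}(a)}e(x,y_0)\,dx\le C\alpha^2\log(1/\alpha).
\]

(b) If $\lambda>\lambda^\flat(y_0)$, there is a point $(x,y)$ with $\lambda/2\le|x-a|\le\lambda$, $|y-y_0|\le\lambda/\alpha$, and $e(x,y)\ge\alpha^2/\lambda^2$.

(c) For any two slices, $|a(y_1)-a(y_0)|\le\max\{\lambda(y_0),\ \lambda(y_1),\ \alpha|y_1-y_0|\}$.
\end{lemma}

\begin{proof}
The inequality in (a) holds because $\lambda\ge\lambda^\flat(y_0)$. In the case of equality, the choice of $a$ and \eqref{cone} give $e(x,y_0)\le\alpha^2\max\{\lambda,|x-a|\}^{-2}$, which we integrate.

For (b), take a point at which \eqref{cone} fails when $\lambda$ is replaced by $\max\{\lambda^\flat(y_0),\lambda/2\}$. Since \eqref{cone} holds for $\lambda$ itself, this point has $|x-a|\le\lambda$, and the other properties follow.

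For (c), suppose that $|a(y_1)-a(y_0)|>\max\{\lambda(y_0),\alpha|y_1-y_0|\}$. Applying \eqref{cone} at the point $(a(y_1),y_1)$, we get $|a(y_1)-a(y_0)|\le\alpha\,e(a(y_1),y_1)^{-1/2}\le\lambda(y_1)$.
\end{proof}

\begin{prop}\label{prop:graph}
Let $G\subset B_{1/2}$ be a nonempty set on which $f>0$, $|a|\le\alpha$ and $\lambda\le\alpha$. Put $\eps=20\alpha$ and
\[
\sigma(y)=\inf_{y_0\in G}\left(|y-y_0|+\lambda(y_0)/\alpha\right).
\]
Then $\sigma$ is positive and $1$-Lipschitz, and $\kappa\le\eps\sigma$. There is an $\eps$-Lipschitz map $h:\R^m\to\R^2$, vanishing outside $B_5$, with $|h|\le\eps$ and the following properties.

(a) If $(x,y)\in D_2\times B_3$ and $|x-h(y)|\ge\eps\sigma(y)$, then $|x-h(y)|^2e(x,y)\le\eps^2$.

(b) If $y_0\in G$ and $|y-y_0|\le\lambda(y_0)/\alpha$, then $D_{\sigma(y)}(h(y))\subset D_{3\lambda(y_0)/\alpha}(a(y_0))$.
\end{prop}

\begin{proof}
The claims about $\sigma$ hold because $\lambda\ge\max\{\kappa,\alpha(\max e)^{-1/2}\}$. For $i=1,2$, define
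\[
\tilde h^i(y)=\inf_{y_0\in G}\left(a^i(y_0)+\alpha|y-y_0|+\lambda(y_0)\right).
\]
This function is $\alpha$-Lipschitz. By Lemma \ref{lemma:scale}(c), $|\tilde h^i(y_0)-a^i(y_0)|\le\lambda(y_0)$ for all $y_0\in G$. Also $|\tilde h|\le12\alpha$ on $B_5$. Let $h$ be the product of $\tilde h$ with a $1$-Lipschitz cutoff for $B_4\subset B_5$. Then $h$ is $\eps$-Lipschitz, $|h|\le\eps$, and
\begin{equation}\label{hclose}
|h(y)-a(y_0)|\le\sqrt2\left(\alpha|y-y_0|+\lambda(y_0)\right)\qquad(y\in B_4,\ y_0\in G).
\end{equation}

For (a), choose $y_0\in G$ with $|y-y_0|+\lambda(y_0)/\alpha\le2\sigma(y)$. Then $|h(y)-a(y_0)|\le3\alpha\sigma(y)$ by \eqref{hclose}, so
\[
|x-a(y_0)|\ge\tfrac{17}{20}|x-h(y)|>2\alpha\sigma(y)\ge\max\{\lambda(y_0),\ \alpha|y-y_0|\},
\]
and \eqref{cone} applies. For (b), we have $\sigma(y)\le2\lambda(y_0)/\alpha$, while \eqref{hclose} gives $|h(y)-a(y_0)|\le3\lambda(y_0)\le\lambda(y_0)/\alpha$.
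\end{proof}

\section{Energy estimate in annular regions}\label{sec:neck}

Fix $\Lambda\ge1$. In this section constants may also depend on $\Lambda$, and $\eps>0$ is small in terms of $n,N,F,\Lambda$. Let $u$ be a solution with parameter $\kappa$, evaluated at time zero on $D_2\times B_4$. We are given a map $h:\R^m\to\R^2$ and a function $\sigma:\R^m\to(0,\infty)$. On each slice we use polar coordinates $(s,\vartheta)$ centered at $h(y)$, so that
\[
s=|x-h(y)|.
\]
We assume the following.
\begin{itemize}
\item[(H1)] The metric is $\eps$-close to the Euclidean metric in $C^1$, and
\[
\int_{D_2\times B_4}e(u)\,dz\le\Lambda,\qquad\int_{D_2\times B_4}\gamma(u)\,dz\le\eps^2.
\]
\item[(H2)] The map $h$ is $\eps$-Lipschitz, vanishes outside $B_5$, and has $|h|\le\eps$. The function $\sigma$ is $1$-Lipschitz, and $\kappa\le\eps\sigma$.
\item[(H3)] We have $s^2e(u)\le\eps^2$ on $\Omega=\{y\in B_3,\ \eps\sigma(y)\le s\le1\}$.
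\item[(H4)] If $y\in B_2$ and $\sigma(y)\le1$, then $\int_{B_{\sigma(y)}(y)}f\le\Lambda\sigma(y)^m$.
\end{itemize}

\subsection{Angular energy}

\begin{lemma}\label{lemma:angular}
On $\Omega'=\{y\in B_2,\ 2\eps\sigma(y)\le s\le\frac12\}$, we have
\[
\int_{\Omega'}s^{-2}|\p_\vartheta u|^2\,dz\le C\eps.
\]
\end{lemma}

\begin{proof}
If $\kappa>0$, then $\kappa\le s$ on $\Omega$, so $F(u)\le s^2V(u)\le\eps^2$ there. For any $\kappa\ge0$, we can therefore write $u=v+q$ on $\Omega$, where $v$ is the nearest point of $N$ and
\[
|q|^2\le s^2V(u)\le\eps^2,\qquad|\nabla v|+|\nabla q|\le C|\nabla u|.
\]
(If $\kappa=0$ then $q=0$.) Let $P$ be the orthogonal projection onto $T_vN$. Both equations imply
\begin{equation}\label{weakeq}
P(\p_tu-\Delta_gu)=0,\qquad q\cdot(\p_tu-\Delta_gu)\le0.
\end{equation}
Differentiating $Pq=0$ gives $|P\nabla q|\le C\eps|\nabla u|$.

The set $\Omega$ is a union of circles on which $y$ and $s$ are constant. Let $\bar v$ be the mean of $v$ over these circles. By (H3), $|v-\bar v|\le C\eps$. Wirtinger's inequality, and differentiation of the mean using $|\nabla h|\le1$, give
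\begin{equation}\label{circle}
\oint\left(s^{-2}|v-\bar v|^2+|\nabla\bar v|^2\right)d\vartheta\le C\oint|\nabla u|^2\,d\vartheta
\end{equation}
on almost every circle.

Let $\zeta$ be a cutoff for $B_2\subset B_3$, and define
\[
\psi=\zeta(y)\,\chi(2s)\Big(1-\chi\Big(\frac s{\eps\sigma(y)}\Big)\Big),\qquad\xi=\psi\left(P(v-\bar v)+q\right).
\]
The function $\psi$ is Lipschitz, is supported in $\Omega$, equals one on $\Omega'$, and is constant on each circle. We have $|\nabla\psi|\le C/s$. On each slice, $\nabla_x\psi$ is supported in the two annuli $\{\eps\sigma\le s\le2\eps\sigma\}$ and $\{\frac12\le s\le1\}$. By \eqref{circle} and the bound on $q$, we have $\|\xi\|_{L^2}+\|\nabla\xi\|_{L^2}\le C$.

By \eqref{weakeq}, $\int(\p_tu\cdot\xi+\langle du,d\xi\rangle)\,dV\le0$. According to (H1), the terms containing $\p_tu$, $\nabla_yu$, or the deviation of the metric are $O(\eps)$. Hence
\begin{equation}\label{tested}
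\int\nabla_xu\cdot\nabla_x\xi\,dz\le C\eps.
\end{equation}
On the other hand, $P\nabla u=\nabla v+O(\eps|\nabla u|)$ and $\nabla v\cdot\nabla q=O(\eps|\nabla u|^2)$, so
\begin{align*}
\nabla_xu\cdot\nabla_x\xi\ge{}&\psi\left(\nabla_xv\cdot\nabla_x(v-\bar v)+|\nabla_xq|^2\right)\\
&-C\eps\,\psi\left(|\nabla u|^2+|\nabla\bar v|^2\right)-C\eps|\nabla u||\nabla_x\psi|.
\end{align*}
The first error term has integral $O(\eps)$, by \eqref{circle}. The second is at most $C\eps^2s^{-2}$ and is supported in the two annuli, so it has integral $O(\eps^2)$. Finally, on each circle,
\[
\oint\nabla_xv\cdot\nabla_x(v-\bar v)\,d\vartheta=\oint\left(s^{-2}|\p_\vartheta v|^2+|\p_s(v-\bar v)|^2\right)d\vartheta.
\]
Thus \eqref{tested} yields $\int\psi\,(s^{-2}|\p_\vartheta v|^2+|\nabla_xq|^2)\,dz\le C\eps$, which implies the lemma.
\end{proof}

\subsection{Affine approximation}

Let $\eta\ge0$ be a smooth even function of integral one, supported in $B_1$. Put $\eta_R=R^{-m}\eta(\cdot/R)$, and let $\ell=\ell_{y_0,R}$ be the first-order Taylor polynomial of $h*\eta_R$ at $y_0$. Then
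\begin{equation}\label{ellbounds}
|\nabla\ell|\le\eps,\qquad|h-\ell|\le C\eps R\quad\text{on }B_{5R}(y_0).
\end{equation}
We will integrate over the set
\[
\mathcal T=\left\{(y_0,R):\ y_0\in B_{3/2},\ \sigma(y_0)\le R\le\tfrac1{10}\right\}\quad\text{with the measure}\quad d\omega=R^{-m}\,dy_0\,\frac{dR}R.
\]
For $(y_0,R)\in\mathcal T$, we have $\sigma\le4R$ on $B_{3R}(y_0)$, and $\sigma\le6R<1$ on $B_{5R}(y_0)\subset B_2$.

\begin{lemma}\label{lemma:affine}
We have
\[
\int_{\mathcal T}R^{-2}\int_{B_{3R}(y_0)}|h-\ell_{y_0,R}|^2f\,dy\,d\omega\le C\eps^2.
\]
\end{lemma}

\begin{proof}
We start with the unweighted inequality, which is the $L^2$ case of Dorronsoro's theorem \cite{Dor}. For $|y'|\le5R$, the map $y_0\mapsto(h-\ell_{y_0,R})(y_0+y')$ is obtained from $h$ by the Fourier multiplier
\[
\exp(iy'\cdot\xi)-\hat\eta(R\xi)(1+iy'\cdot\xi)=O\left(\min\{R^2|\xi|^2,1\}\right).
\]
Since $\int_0^\infty\min\{R^4|\xi|^4,1\}R^{-3}\,dR=|\xi|^2$, Plancherel's theorem gives
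\begin{equation}\label{dor}
\int_{\mathcal T}R^{-2}\int_{B_{5R}(y_0)}|h-\ell|^2\,dy\,d\omega\le C\int_{\R^m}|\nabla h|^2\le C\eps^2.
\end{equation}

To insert the weight $f$, we use the fact that $h-\ell$ is $2\eps$-Lipschitz:
\[
|h-\ell|^2(y)\le C\sigma(y)^{-m}\int_{B_{\sigma(y)/2}(y)}|h-\ell|^2\,dy'+C\eps^2\sigma(y)^2.
\]
Multiply by $f(y)$ and integrate over $B_{3R}(y_0)$. If $|y-y'|\le\sigma(y)/2$, then $y'\in B_{5R}(y_0)$, $|y-y'|\le\sigma(y')$, and $\sigma(y)\ge\frac23\sigma(y')$. Fubini's theorem and (H4), applied at $y'$, therefore give
\[
\int_{B_{3R}(y_0)}|h-\ell|^2f\le C\int_{B_{5R}(y_0)}|h-\ell|^2+C\eps^2\int_{B_{3R}(y_0)}\sigma^2f.
\]
The first term is handled by \eqref{dor}. The second contributes at most
\[
C\eps^2\int_{B_2}f(y)\,\sigma(y)^2\int_{\sigma(y)/4}^\infty R^{-3}\,dR\,dy\le C\eps^2.\qedhere
\]
\end{proof}

\subsection{Radial energy}

\begin{thm}\label{thm:neck}
Under assumptions {\rm(H1)--(H4)}, the neck region
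\[
U=\left\{y\in B_1,\ \sigma(y)\le s\le\tfrac1{10}\sqrt\eps\right\}
\]
satisfies
\[
\int_Ue(u)\,dz\le C\eps.
\]
\end{thm}

\begin{proof}
Write $e=e(u)$, and put $b=s^{-2}|\p_\vartheta u|^2+|\nabla_yu|^2+2V$. By Lemma \ref{lemma:angular} and (H1),
\begin{equation}\label{bsmall}
\int_{\Omega'}b\,dz\le C\eps.
\end{equation}

\emph{Step 1: a single location and scale.} Fix $(y_0,R)\in\mathcal T$, and set
\[
r=\sqrt\eps\,R,\qquad\ell=\ell_{y_0,R},\qquad z_0=(\ell(y_0),y_0).
\]
Let $\Pi$ be the graph of $\ell$. Define $z^\top$, $w$, $X$ and $W$ as in \S\ref{ss:dilation}, using the constant metric $g_0=g(z_0)$. The $g_0$-normal projection differs from the projection onto the $x$-plane by $O(\eps)$, and $w$ is the normal projection of $(x-\ell(y),0)$. Hence
\[
|w-(x-\ell(y),0)|\le C\eps|x-\ell(y)|,\qquad|z^\top-(0,y-y_0)|\le C\eps|z-z_0|.
\]
Together with \eqref{ellbounds}, this shows that $X$ and $W$ are supported in
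\[
Q=\left\{|y-y_0|<3R,\ s\le3r\right\},
\]
and that
\begin{equation}\label{wclose}
|w-(x-h(y),0)|\le C\sqrt\eps\,r\quad\text{on }Q.
\end{equation}
We draw three consequences.
\begin{itemize}
\item[(i)] On $\supp W$ we have $r/2\le s\le3r$ and $\eps\sigma(y)\le4\eps R\le8\sqrt\eps\,s$. In particular, $\supp W\subset\Omega'$.
\item[(ii)] We have $W\le C$ everywhere, and $W\ge c>0$ where $|y-y_0|\le R/2$ and $\frac75r\le s\le\frac85r$.
\item[(iii)] On $\supp W$, the vector $\hat w$ differs from $\p_s$ by $O(\sqrt\eps)$.
\end{itemize}
Let $S_0$ and $e_0$ be the stress-energy tensor and energy density computed with $g_0$. For the Euclidean metric we would have $|\p_su|^2-e=e-b$ exactly. So (iii) and (H1) give
\begin{equation}\label{radial}
|du(\hat w)|^2-e_0\ge(1-C\sqrt\eps)\,e-b\ge\tfrac12e-b\quad\text{on }\supp W.
\end{equation}

On $Q$ we have $|X|\le Cr$, $|\nabla X|\le C$ and $|g-g_0|\le C\eps R$, and the Christoffel symbols of $g$ are $O(\eps)$. Freezing the metric in \eqref{stress} therefore gives
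\[
-\int\langle S_0,\nabla X\rangle_{g_0}\,dV_{g_0}\le C\int_Q\left(\eps R\,e+r|\p_tu||\nabla u|\right)dz.
\]
We bound the left side from below by Lemma \ref{lemma:dilation} and \eqref{radial}. Since $|w|\le C(s+|h-\ell|)$, the result is
\begin{equation}\label{onescale}
\int We\,dz\le2\int Wb\,dz+CR^{-2}\int_Q\left(s^2+|h-\ell|^2\right)e\,dz+CR\int_Q\left(\eps e+|\p_tu||\nabla u|\right)dz.
\end{equation}

\emph{Step 2: summation.} Integrate \eqref{onescale} over $\mathcal T$ with respect to $d\omega$, and let $\overline W(z)=\int_{\mathcal T}W(z)\,d\omega$. By (i) and (ii), $\overline W\le C\mathbf 1_{\Omega'}$.

We claim that $\overline W\ge c>0$ on $U$. Given $z\in U$, consider the pairs $(y_0,R)$ with $|y-y_0|\le R/2$ and $\frac75r\le s\le\frac85r$. They satisfy $R\le\frac1{14}$, $y_0\in B_{3/2}$, and
\[
\sigma(y_0)\le s+R/2\le R.
\]
So they belong to $\mathcal T$. They form a set of fixed positive $\omega$-measure, and the claim follows from (ii).

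The left side of \eqref{onescale} thus integrates to at least $c\int_Ue$. The first term on the right integrates to at most $C\eps$, by \eqref{bsmall}. For the term containing $s^2$, a point $z$ lies in $Q$ only if $|y-y_0|<3R$ and $R\ge s/(3\sqrt\eps)$. Hence
\[
\int_{\mathcal T}R^{-2}\int_Qs^2e\,dz\,d\omega\le C\int_{D_2\times B_4}e\,s^2\int_{s/(3\sqrt\eps)}^\infty R^{-3}\,dR\,dz\le C\eps.
\]
This is where we gain from taking $r\ll R$. The term containing $|h-\ell|^2$ contributes at most $C\eps^2$, by Lemma \ref{lemma:affine}. The last term contributes at most
\[
C\int_0^{1/10}dR\int_{D_2\times B_4}\left(\eps e+|\p_tu||\nabla u|\right)dz\le C\eps,
\]
by (H1). This completes the proof.
\end{proof}

\section{Bubbling and the energy identity}

\subsection{The outermost bubble}

\begin{prop}\label{prop:outermost}
Let $u_k$ be cylindrical with limit measure $\theta\delta_0$, where $\theta>0$, and let $0<\theta'<\theta$. After passing to a subsequence, there are bounded points $(z_k,t_k)$ and scales $\lambda_k\to0$ such that
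\[
\tilde u_k(z,t)=u_k(z_k+\lambda_kz,\ t_k+\lambda_k^2t)
\]
is cylindrical, and its limit measure $\mu=\frac12|\nabla\phi|^2dx+\sum_i\theta_i\delta_{x_i}$ satisfies
\[
\theta'\le\mu(\R^2)\le\theta,\qquad\theta_i\le\theta-\eps_1\quad\text{for all }i.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{lemma:slices}; the time translation made there is $t_k$. From now on we work at time zero. Constants may depend on $\theta$. Fix a small $\alpha>0$, to be chosen depending on $\theta$ and $\theta'$, and put $\eps=20\alpha$.

\emph{Step 1: the neck has small energy.} By \eqref{goodf}, $f_k\to\theta$ uniformly on $G$. By Lemma \ref{lemma:cylindrical}, $\kappa_k\to0$ and $e(u_k)\to0$ locally uniformly on $\{x\ne0\}$. It follows that, uniformly for $y_0\in G$, the maximum of $e(u_k)(\cdot,y_0)$ tends to infinity, while the center $a(y_0)$ and the scale $\lambda(y_0)$ of $u_k$ tend to zero.

For large $k$, Proposition \ref{prop:graph} therefore provides $h=h_k$ and $\sigma=\sigma_k$ satisfying (H2) and (H3). Assumption (H1) holds by \eqref{goodtime}, with $\Lambda=C(n)(1+\theta)$. For (H4), note that $B_{\sigma(y)}(y)\subset B_{3\sigma(y)}(y_0)$ for some $y_0\in G$, and use \eqref{goodf}. So Theorem \ref{thm:neck} applies. On $\{s\ge\frac1{10}\sqrt\eps\}$ we have $|x|\ge\frac1{10}\sqrt\eps-\eps>0$, and the energy of this region tends to zero. Consequently, the continuous function
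\[
\mathcal N_k(y)=\int_{D_2\setminus D_{\sigma(y)}(h(y))}e(u_k)(x,y)\,dx
\]
satisfies $\int_{B_1}\mathcal N_k\le C\alpha$ for large $k$.

\emph{Step 2: choice of slice.} Since $|G|\ge\frac12|B_{1/2}|$, the weak-type maximal inequality gives a point $y_k\in G$ such that
\[
|B_R|^{-1}\int_{B_R(y_k)}\mathcal N_k\le C\alpha\qquad(0<R\le\tfrac12).
\]
Put $a_k=a(y_k)$, $\lambda_k=\lambda(y_k)$ and $z_k=(a_k,y_k)$. By \eqref{goodf} and Proposition \ref{prop:graph}(b), for large $k$ we have
\begin{equation}\label{core}
|B_R|^{-1}\int_{D_{3\lambda_k/\alpha}(a_k)\times B_R(y_k)}e(u_k)\ge\theta-C\alpha\qquad(0<R\le\lambda_k).
\end{equation}

By scaling and \eqref{goodgamma}, $\gamma(\tilde u_k)\to0$ in $L^1_\loc$. By \eqref{goodf} and Lemma \ref{lemma:cylindrical}(a), a subsequence of $\tilde u_k$ is cylindrical, with $\mu(\R^2)\le\theta$. Taking $R=\lambda_k$ in \eqref{core} gives $\mu(\bar D_{3/\alpha})\ge\theta-C\alpha$, which is at least $\theta'$ if $\alpha$ is small. Now Lemma \ref{lemma:cylindrical}(b) shows that $\mu$ has the stated form and that $\kappa_k/\lambda_k\to0$.

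\emph{Step 3: the limit is not a single atom.} Letting $R\to0$ in \eqref{core}, we see that the disc $D_{3\lambda_k/\alpha}(a_k)$ in the slice over $y_k$ has energy at least $\theta'$. For small $\alpha$, this rules out equality in Lemma \ref{lemma:scale}(a). Since also $\lambda_k>\kappa_k$, we have $\lambda_k>\lambda^\flat(y_k)$ for large $k$.

By Lemma \ref{lemma:scale}(a) and (b), we have $e(\tilde u_k(0))\ge\alpha^2$ both at the origin and at some point with $\frac12\le|x|\le1$ and $|y|\le1/\alpha$. By Lemma \ref{lemma:cylindrical}(c), $\supp\mu$ contains at least two points. So either $\phi$ is nonconstant or $\mu$ has at least two atoms. In both cases, the complement of each $x_i$ has mass at least $\eps_1$.
\end{proof}

\subsection{Induction on the density}

Fix a sequence of solutions, a point $(p,t_0)$, and normal coordinates at $p$. Let $\mathcal E\subset[0,\infty)$ be the set of finite sums of energies of bubbles at $(p,t_0)$, including the empty sum.

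\begin{lemma}\label{lemma:closed}
The set $\mathcal E$ is closed.
\end{lemma}

\begin{proof}
Every bubble has energy at least $\eps_1$, so a bounded sum has boundedly many terms. It is therefore enough to consider bubbles $\phi_l$ with $E(\phi_l)\to E_\infty$ and show that $E_\infty\in\mathcal E$.

We use the bubble-tree theorem for harmonic maps of $S^2$ \cite{Parker}. Along a subsequence, it gives $E_\infty=\sum_iE(\psi_i)$, where each of the finitely many $\psi_i$ is a nonconstant harmonic sphere and is the limit, away from finitely many points, of $\phi_l\circ\Psi_l$ for some M\"obius transformations $\Psi_l$. Every M\"obius transformation is a rotation of $S^2$ followed by a map $x\mapsto a+\rho x$ with $\rho>0$. After passing to a subsequence and composing $\psi_i$ with a rotation, we may assume that $\Psi_l(x)=a_l+\rho_lx$. Then $\phi_l\circ\Psi_l$ is a bubble, and $\phi_l\circ\Psi_l\to\psi_i$ in $L^2_\loc$. By a diagonal argument, $\psi_i$ is a bubble.
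\end{proof}

\begin{thm}\label{thm:cylindrical}
If a blow-up sequence at $(p,t_0)$ is cylindrical with limit measure $\theta\delta_0$, then $\theta\in\mathcal E$.
\end{thm}

\begin{proof}
We prove the statement for $\theta<l\eps_1$ by induction on $l$. If $l=1$, then $\theta=0$ by Lemma \ref{lemma:cylindrical}(b).

Suppose that $0<\theta<(l+1)\eps_1$, and let $0<\theta'<\theta$. The sequence $\tilde u_k$ of Proposition \ref{prop:outermost} is again a blow-up sequence at $(p,t_0)$, so $\phi$ is either constant or a bubble.

Fix $i$. Rescaling $\tilde u_k$ about $(x_i,0,0)$ by a fixed factor $\rho$ gives a cylindrical sequence, whose limit measure tends weakly to $\theta_i\delta_0$ as $\rho\to0$. Letting $\rho=\rho_k\to0$ slowly enough, we obtain a cylindrical blow-up sequence with limit measure $\theta_i\delta_0$. Since $\theta_i<l\eps_1$, the induction hypothesis gives $\theta_i\in\mathcal E$.

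Therefore $E(\phi)+\sum_i\theta_i\in\mathcal E\cap[\theta',\theta]$. Let $\theta'\nearrow\theta$ and apply Lemma \ref{lemma:closed}.
\end{proof}

\subsection{The concentration set}\label{ss:concentration}

Let $u_k$ be as in Theorem \ref{thm:sequences}. By \eqref{energy}, the energies $\int_Me(u_k(t))$ and the dissipation $\int_0^T\!\int_M|\p_tu_k|^2$ are uniformly bounded. For each $\varphi\in C^1(M)$, the functions $t\mapsto\int\varphi\,e(u_k(t))$ have uniformly bounded variation. By Helly's theorem, we may pass to a subsequence such that
\[
u_k\rightharpoonup u,\qquad e(u_k(t))\,dV\rightharpoonup\mu_t\ \text{ for all }t<T,\qquad|\p_tu_k|^2\,dV\,dt\rightharpoonup\beta,
\]
where $\beta$ is a finite measure on $M\times(0,T)$. The left limits $\mu_{t-}$ exist, and they equal $\mu_t$ for all but countably many $t$.

Rectifiability at almost every time is proved in \cite{LT,LW3}. We need it at every time, so we include an argument.

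\begin{prop}\label{prop:rectifiable}
Let $t_0\in(0,T]$. There is a closed, countably $m$-rectifiable set $\Sigma$ with $\HH^m(\Sigma)<\infty$ such that
\[
\mu_{t_0-}=\tfrac12|du(t_0)|^2\,dV+\theta\,\HH^m\res\Sigma.
\]
Every point outside $\Sigma$ has a neighborhood on which $u$ is smooth up to time $t_0$. For $\HH^m$-almost every $p\in\Sigma$, there is a cylindrical blow-up sequence at $(p,t_0)$ with limit measure $\theta(p)\delta_0$, in normal coordinates where the approximate tangent space of $\Sigma$ is $\{x=0\}$.
\end{prop}

\begin{proof}
Constants may depend on $M$, $t_0$ and the energy bound. Applying \eqref{monotonicity} with center at time $t+r^2$ gives
\begin{equation}\label{growth}
\int_{\BB_r(p)}e(u_k(t))\,dV\le Cr^m\qquad(p\in M,\ r>0,\ t_0/2\le t<t_0).
\end{equation}
The measures $\mu_t$ and $\mu_{t_0-}$ inherit this bound.

\emph{Step 1: the exceptional set.} Put
\[
\mathcal D(p,r)=r^{-m}\beta\left(\BB_r(p)\times(t_0-r^2,t_0)\right),\qquad Z=\Big\{p:\limsup_{r\to0}\mathcal D(p,r)>0\Big\}.
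\]
By the Vitali covering lemma, the set where this upper limit exceeds $c$ has $\HH^m$-measure at most $Cc^{-1}\beta(M\times(t_0-\tau,t_0))$, for every $\tau>0$. Letting $\tau\to0$, we get $\HH^m(Z)=0$.

\emph{Step 2: the density exists off $Z$.} Fix $p\notin Z$ and normal coordinates at $p$. For $\tau<0$, let $\mu^r_\tau$ be the image of $r^{-m}\mu_{t_0+r^2\tau}$ under $z\mapsto z/r$. Define $\mu^r_0$ in the same way from $\mu_{t_0-}$. For $\varphi\in C^1_c(\BB_R)$ and $-R^2<\tau<0$, \eqref{energy} and \eqref{growth} give
\begin{equation}\label{frozen}
|\mu^r_\tau(\varphi)-\mu^r_0(\varphi)|\le C_{\varphi,R}\left(\mathcal D(p,Rr)+\mathcal D(p,Rr)^{1/2}\right)\to0\qquad(r\to0).
\end{equation}
The inequality \eqref{monotonicity} passes to the measures $\mu_t$, so the corresponding function $\Phi(\rho)$ has a limit $\Theta$ as $\rho\to0$. By \eqref{growth} and \eqref{frozen}, any weak limit $\bar\mu$ of $\mu_0^r$ along a sequence $r\to0$ satisfies
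\[
\int\exp\left(-|z|^2/4\rho^2\right)d\bar\mu=\Theta\rho^m\quad\text{for all }\rho>0.
\]
By uniqueness of the Laplace transform, $\bar\mu(\BB_R)=\theta(p)|B_R|$ for all $R$, where $\theta(p)$ is a dimensional constant times $\Theta$. Hence $\mu_{t_0-}$ has $m$-dimensional density $\theta(p)$ at $p$. Moreover, by dominated convergence,
\begin{equation}\label{spacetimedensity}
r^{-n}\int_{t_0-r^2}^{t_0}\mu_t(\BB_r(p))\,dt\to\theta(p)|B_1|\qquad(r\to0).
\end{equation}

\emph{Step 3: rectifiability.} Let $\Sigma$ be the set of all $p\in M$ at which the left side of \eqref{spacetimedensity} has lower limit at least $\eps_0/2$.

If $p\notin\Sigma$, that quantity is less than $\eps_0/2$ for some arbitrarily small $r$. Theorem \ref{thm:epsreg} then applies to $u_k$, for large $k$, on cylinders of a fixed slightly smaller radius ending at any time $t'<t_0$ close to $t_0$. So there is a neighborhood $O$ of $p$ on which, for times just below $t_0$, the map $u$ is a smooth solution of \eqref{hm} with uniformly bounded gradient, and $\mu_t=\frac12|du(t)|^2dV$ for almost every such $t$. It follows that $u$ extends smoothly to time $t_0$ on $O$, that $\mu_{t_0-}=\frac12|du(t_0)|^2dV$ on $O$, and that $O\cap\Sigma=\emptyset$. In particular, $\Sigma$ is closed.

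By \eqref{spacetimedensity}, $\theta\ge\eps_0/(2|B_1|)$ on $\Sigma\setminus Z$. Together with \eqref{growth} and $\HH^m(Z)=0$, this shows that $\nu=\mu_{t_0-}\res\Sigma$ is comparable to $\HH^m\res\Sigma$ from above and below. In particular, $\HH^m(\Sigma)<\infty$. The measure $|du(t_0)|^2dV$ has $m$-dimensional density zero at $\HH^m$-almost every point \cite[\S2.4.3]{EG}. So $\nu$ has the positive, finite density $\theta$ at $\nu$-almost every point.

By Preiss's theorem \cite{Preiss}, a Radon measure on Euclidean space with this property is $m$-rectifiable. We apply it after embedding $M$ isometrically, which does not change densities. Thus $\Sigma$ is rectifiable and $\nu=\theta\,\HH^m\res\Sigma$. At almost every $p\in\Sigma\setminus Z$, in suitable normal coordinates, we then have
\begin{equation}\label{tangent}
\mu_0^r\rightharpoonup\theta(p)\,\delta_0\otimes dy\qquad(r\to0).
\end{equation}

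\emph{Step 4: the blow-up sequence.} Fix such a point $p$. For $j\in\mathbb N$, consider the maps
\[
v(z,t)=u_k\left(rz,\ t_0-2j^2r^2+r^2t\right)\quad\text{on }\BB_j\times(-j^2,j^2).
\]
Let $k\to\infty$ and then $r\to0$. Since $p\notin Z$, we have $\int\!\!\int|\p_tv|^2\to0$ over this cylinder. By \eqref{frozen} and \eqref{tangent}, $e(v(0))\,dz\rightharpoonup\theta(p)\delta_0\otimes dy$. Choosing $r_j\le j^{-2}$ small enough and then $k_j$ large enough, we obtain a blow-up sequence $v_j$ with $\p_tv_j\to0$ in $L^2_\loc$ and
\[
e(v_j(0))\,dz\rightharpoonup\theta(p)\,\delta_0\otimes dy.
\]
By Lemma \ref{lemma:static}, $e(v_j)\,dz\,dt\rightharpoonup\theta(p)\,\delta_0\otimes dy\,dt$.

Finally, insert $X=\zeta(z)\,(x,0)$ in \eqref{stress}, where $\zeta\in C_c^\infty(\R^n)$ is nonnegative, and integrate over a bounded time interval $I$. Since $2e-|\nabla_xv_j|^2=|\nabla_yv_j|^2+2V$ for the Euclidean metric, we get
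\[
\int_I\int\zeta\left(|\nabla_yv_j|^2+2V(v_j)\right)\le C\int_I\int|x|\,|\nabla\zeta|\,e(v_j)+o(1)\to0.
\]
Hence $v_j$ is cylindrical.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:sequences}}

The existence of the limits in Theorem \ref{thm:sequences} was shown at the start of \S\ref{ss:concentration}, and the form of $\mu_{t-}$ is given by Proposition \ref{prop:rectifiable}. At almost every $p\in\Sigma$, that proposition supplies a cylindrical blow-up sequence with limit measure $\theta(p)\delta_0$. By Theorem \ref{thm:cylindrical}, $\theta(p)$ is a finite sum of energies of bubbles at $(p,t)$. This proves Theorem \ref{thm:sequences}.

For Theorem \ref{thm:main} with $T<\infty$, take $u_k=u$ and $\kappa_k=0$, and apply Theorem \ref{thm:sequences} at $t=T$. The smooth convergence away from $\Sigma$ is part of Proposition \ref{prop:rectifiable}.

If $T=\infty$, take $u_k(t)=u(t_k-1+t)$ for $0\le t<2$. The dissipation of $u_k$ tends to zero, so $\mu_t$ is independent of $t$ by \eqref{energy}. The claim follows from Theorem \ref{thm:sequences} at $t=1$. \qed

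\end{document}
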